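\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Hh}{\mathbb H}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GE}{GE}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{Plane-like minimal surfaces in isotropic random environments}
\author{Claude}
\date{Autonomous unpublished manuscript}

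\begin{document}

\begin{abstract}
We study $d$-dimensional hypersurfaces in $\R^{d+1}$ that minimize area weighted by a rotationally invariant random environment built from a Poisson process. The surfaces need not be graphs, the area is not replaced by a Dirichlet energy, and the disorder may be arbitrarily strong.

We prove that stationary entire minimizers at finite mean distance from a given hyperplane exist if and only if $d\ge5$, in which case one can find a minimizer whose distance has all moments finite. At scale $L$, we bound the heights by $L^{(4-d)/4}$ for $d=2,3$ and by $\log L$ for $d=4$. This confirms the predicted critical dimension four for the area functional itself.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Can an infinite area-minimizing hypersurface in an inhomogeneous medium stay close to a hyperplane? For periodic media the answer is yes, in every dimension and direction, by a theorem of Caffarelli and de la Llave~\cite{CL}. For random media with short-range correlations, the answer is predicted to be yes exactly when the surface has dimension $d\ge5$.

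Dembin, Elboim, Hadas and Peled~\cite{DEHP} established this threshold for the \emph{harmonic} model, in which the surface is a graph and its area is replaced by the Dirichlet energy. Dembin, Elboim and Peled~\cite{DEP} did so for strongly correlated disorder. Both works shift the surface and the disorder together. The law of the disorder is unchanged, the energy changes by an explicit linear functional of the height, and concentration of the minimal energy forces this functional to be small.

For the area functional, a shift measures an unknown nonlinear function of the microscopic normal instead of the height. To our knowledge, the threshold has remained open for every model of area-minimizing surfaces in a continuum environment with short-range correlations. We determine it for a class of isotropic environments by \emph{bending} the surface and the disorder instead of shifting them.
\begin{enumerate}
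\item In high dimensions ($d\ge5$), every hyperplane is followed by an entire minimizer, at a distance with finite moments of all orders.
\item In low and critical dimensions ($d\le4$), no stationary entire minimizer follows a hyperplane at finite mean distance.
\item In finite volume, the heights satisfy bounds of the same order as those proved in~\cite{DEHP} for the harmonic model.
\end{enumerate}

\subsection{The model}
Write points of $\R^{d+1}$ as $x=(y,t)$ with $y\in\R^d$. Let $e$ be the upward unit vector and let $\Hh:=\{t<0\}$. Fix $\kappa>0$ and a nondecreasing $C^2$ function $g:[0,\infty)\to(0,\infty)$ that is constant on $[1,\infty)$ and satisfies $g(r)>g(0)$ for $r>0$. The ratio $g(1)/g(0)$ is unrestricted.

The \emph{disorder} is a Poisson process $\Pi$ of intensity $\kappa$. The \emph{area} in $\Omega$ of a set $E$ of locally finite perimeter is
\begin{equation}
A^\Pi(E;\Omega):=\int_{\partial^*E\cap\Omega}a^\Pi\,d\cH^d,\qquad a^\Pi(x):=g(\dist(x,\Pi)).
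\end{equation}
This is the Riemannian area for a random conformal metric, in which the points of $\Pi$ attract the surface. Sets are identified up to null sets. We call $E$ an \emph{entire minimizer} if $A^\Pi(E;B)\le A^\Pi(F;B)$ for each open ball $B$ and each $F$ with $F\triangle E\Subset B$. The \emph{height} of $E$ near $y$ is
\begin{equation}
h_E(y):=\esssup\{|t|:(y',t)\in E\triangle\Hh,\ |y'-y|<1\},
\end{equation}
which is zero when this set is null.

A \emph{stationary plane-like minimizer} is a random pair $(\Pi,E)$ with the following properties: $\Pi$ is the disorder, $E$ is almost surely an entire minimizer, the joint law is invariant under horizontal translations, and $\E\,h_E(0)<\infty$. The set $E$ may use additional randomness. Since $\Pi$ is invariant under rigid motions, any hyperplane can play the role of $\{t=0\}$.

For the finite-volume model, let $L\ge10$ and $\T_L:=\R^d/L\Z^d$, and take $\Pi$ to be Poisson on $\T_L\times\R$. The Hamiltonian is
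\begin{equation}
H^\Pi(E):=A^\Pi(E;\T_L\times\R)+L^{-2}\int_{E\triangle\Hh}|t|\,dx .
\end{equation}
The second term is a weak spring that fixes the vertical position of the surface. We denote the minimum of $H^\Pi$ by $\GE^\Pi$ and its largest minimizer by $E_L$.

\subsubsection{Background}
The closest earlier results are the following.
\begin{enumerate}
\item Qualitative homogenization of the weighted area is known~\cite{CDSZ,BR}. It gives heights $o(L)$. Energy fluctuations are bounded in~\cite{BR} and, for lattice models, in~\cite{DG}.
\item For $d=1$, Howard and Newman~\cite{HN} used isotropy to prove that the wandering exponent of geodesics in Euclidean first-passage percolation is at most $3/4$.
\item Bovier and K\"ulske~\cite{BK} and Bassan, Gilboa and Peled~\cite{BGP} constructed localized lattice interfaces for $d\ge3$. These require weak disorder and an axis direction, where the lattice pins the surface. That mechanism is absent here.
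\item Further work on the harmonic model includes~\cite{OPW,BAK}.
\end{enumerate}

\subsection{Basic facts}
Constants $C,c>0$ depend only on $d$, $\kappa$, $g$ and, when present, the moment order $p$. Other dependence is indicated.

\begin{prop}\label{prop:basic}
For every locally finite $\Pi$, the Hamiltonian $H^\Pi$ has a largest minimizer $E=E_L$. Let $S$ be the support of its perimeter measure. Then:
\begin{enumerate}
\item $E\triangle\Hh\subset\{|t|\le CL\}$ and $\cH^d(S)\le CL^d$.
\item $\cH^d(S\cap B_r(x))\le Cr^d$ for all $x$ and all $r\le L$.
\item $\min(|E\cap B_r(x)|,|B_r(x)\setminus E|)\ge cr^{d+1}$ for $x\in S$ and $r\le cL$.
\end{enumerate}
\end{prop}

\subsection{Main results}

\subsubsection{High dimensions ($d\ge5$)}
\begin{theorem}\label{thm:high}
Let $d\ge5$. There is a stationary plane-like minimizer with $\E\,h_E(0)^p<\infty$ for every $p$.
\end{theorem}

By the Borel--Cantelli lemma, almost every environment thus contains an entire minimizer with $h_E(y)=o(|y|^\eps)$ for all $\eps>0$. It also follows that the Plateau problem with flat boundary has roughness exponent zero, in the following sense. Here $B_L$ is a ball in $\R^d$.

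\begin{cor}\label{cor:plateau}
Let $d\ge5$ and $\eps,k>0$. Consider the bounded modifications $F$ of $\Hh$ inside $\overline{B_L}\times\R$. With probability at least $1-C_{\eps,k}L^{-k}$, the minimum of $A^\Pi(F;B_{L+1}\times\R)$ is attained by such an $F$ with $F\triangle\Hh\subset\{|t|\le L^\eps\}$.
\end{cor}

\subsubsection{Low and critical dimensions ($d\le4$)}
\begin{theorem}\label{thm:low}
Let $d\le4$. There is no stationary plane-like minimizer, and $\E\,h_{E_L}(0)\to\infty$ as $L\to\infty$.
\end{theorem}

\subsubsection{Heights in finite volume}
Theorem~\ref{thm:high} is deduced from the next estimate.

\begin{theorem}\label{thm:torus}
Let $d\ge2$ and $p\ge2$. For all $L\ge10$,
\begin{equation}
\big(\E\,h_{E_L}(0)^p\big)^{1/p}\le C\,\mathfrak h_L,\qquad
\mathfrak h_L:=\begin{cases}L^{(4-d)/4}&d=2,3,\\ \log L&d=4,\\ 1&d\ge5.\end{cases}
\end{equation}
\end{theorem}

We do not prove uniqueness of minimizers or a rate of divergence in Theorem~\ref{thm:low}. The bounds for $d\le4$ are not expected to be sharp.

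\subsection{Predictions from the physics literature}
The critical dimension comes from the arguments of Larkin~\cite{Lar} and Imry and Ma~\cite{IM}; see~\cite{HH,Fis} for interfaces. Displacing a region of size $\ell$ by a bounded amount should cost energy $\ell^{d-2}$, while the disorder offers a gain of order $\ell^{d/2}$. The first estimate presumes that the surface keeps a positive stiffness down to arbitrarily small slopes. In the harmonic model this is an identity. Here it must be derived, and a coarse-graining error of small but fixed size per unit area would overwhelm both terms.

\subsection{Reader's guide}
Section~\ref{sec:main} adapts the argument of~\cite{DEHP,DEP} to volume-preserving deformations. It shows that the first variation of the energy is small. This first variation integrates a \emph{symmetric} stress against the derivative of the deformation, so infinitesimal rotations do not contribute.

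Section~\ref{sec:loc} tests the stress against bending fields, whose strain is the height times a second derivative. An error in the stress then only multiplies the height, and can be absorbed. For this reason qualitative homogenization suffices. Section~\ref{sec:deloc} proves Theorem~\ref{thm:low}, and Section~\ref{sec:apriori} contains the a priori and homogenization estimates.

Several other ideas are borrowed. Transforming the disorder together with the configuration also appears in Ding and Zhuang~\cite{DZ}. The bending fields are modelled on Kirchhoff's plate theory, and the use of the first variation follows Allard~\cite{All}. The stress is identified by a semiconcavity argument related to that of Bakhtin and Dow~\cite{BD}. The compactness and stopping-time arguments follow~\cite{AL,CP}, and the way we quantify $\Gamma$-convergence follows~\cite{DMM}. Section~\ref{sec:deloc} is in the spirit of Aizenman and Wehr~\cite{AW}.

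\section{Main inequality and first consequences}\label{sec:main}

\subsection{Notation}
The operators $\nabla$ and $\Delta$ act in $y$, while $D$ is the full derivative. We write $\|\cdot\|_p$ for the norm of $L^p(\T_L)$ and $M$ for the Hardy--Littlewood maximal operator. Objects on $\T_L$ are identified with their periodic lifts. Let $\nu$ be the outer normal of $E$, and set
\begin{equation}
u:=1_E-1_\Hh,\qquad \varphi(y):=\int u(y,t)\,dt,\qquad \bar\varphi:=L^{-d}\int_{\T_L}\varphi .
\end{equation}

If $0<\dist(x,\Pi)<1$, let $x-z$ be the lexicographically first nearest point of $\Pi$ to $x$. Otherwise, terms containing $z$ are omitted. For a vector field $X$, define on $\partial^*E$
\begin{align}
V_X(x)&:=a^\Pi(x)\,(I-\nu\otimes\nu):DX(x)+g'(|z|)\frac z{|z|}\cdot\big(X(x)-X(x-z)\big),\\
T(x)&:=a^\Pi(x)\,(I-\nu\otimes\nu)+g'(|z|)\frac{z\otimes z}{|z|}.
\end{align}
The \emph{stress} $T$ is bounded and symmetric. Therefore, in terms of the \emph{strain} $\Sigma:=\frac12(DX+DX^{\mathsf T})$,
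\begin{equation}\label{eq:stress}
|V_X(x)-T(x):\Sigma(x)|\le C\sup_{B_1(x)}|D^2X|.
\end{equation}

\subsection{Main inequality}
The next proposition replaces the main identity of~\cite{DEP}.

\begin{prop}\label{prop:main}
Let $\Phi$ be a diffeomorphism and $x\in\partial^*E\setminus\Pi$. Suppose that $|DX|\le\delta\le c$ and $|D\Phi-I-DX|\le C\delta^2$ on $B_1(x)$. Then the tangential Jacobian $J$ of $\Phi$ satisfies
\begin{equation}
a^{\Phi\Pi}(\Phi x)\,J(x)\le a^\Pi(x)+V_X(x)+C\delta^2 .
\end{equation}
\end{prop}

\begin{proof}
We have $J=1+(I-\nu\otimes\nu):DX+O(\delta^2)$. If $\dist(x,\Pi)\ge1$, then $a^\Pi(x)=\max g$ and the claim follows. Otherwise,
\[
\dist(\Phi x,\Phi\Pi)\le|\Phi(x)-\Phi(x-z)|=|z|+\frac z{|z|}\cdot\big(X(x)-X(x-z)\big)+O(\delta^2).
\]
It remains to use that $g$ is nondecreasing and $C^2$.
\end{proof}

For $E=E_L$, the \emph{first variation} is the random linear functional
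\begin{equation}\label{eq:W}
W(X):=\int_SV_X\,d\cH^d+L^{-2}\int u\,X\cdot e\,dx .
\end{equation}

\subsection{Concentration estimates}
\begin{prop}\label{prop:conc}
Let $K$ be a ball of radius $\ell\in[1,L/10]$, or let $K=\T_L\times\R$ and $\ell=L$. Conditionally on $\Pi\setminus K$, the ground energy differs from its median by at least $r$ with probability at most $4\exp(-cr^2/\ell^d)$.
\end{prop}

\begin{proof}
We use the following form of Talagrand's inequality~\cite{Tal,McD}. Let $f$ be a function of independent coordinates. Suppose that for every $\omega$ there are $c_i(\omega)\ge0$ with $\sum_ic_i(\omega)^2\le v$ such that
\[
f(\omega')\le f(\omega)+\sum_{i:\,\omega'_i\ne\omega_i}c_i(\omega)\qquad\text{for all }\omega'.
\]
Then $\P(|f-\operatorname{Med}f|\ge r)\le4\exp(-r^2/4v)$.

Partition $K$ by a grid of cubes of side comparable to one, and let $\omega_i$ be the restriction of $\Pi$ to the $i$th cell. Only finitely many cells matter, by Proposition~\ref{prop:basic}(1). Using $E_L(\omega)$ as a competitor for $\omega'$, we may take $c_i$ to be $g(1)$ times the Euclidean area of $S$ within distance $1$ of the cell. Proposition~\ref{prop:basic} gives $c_i\le C$ and $\sum_ic_i\le C\ell^d$.
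\end{proof}

\begin{lemma}[The first variation is small]\label{lem:small}
Let $X$ be smooth, divergence free and supported in a ball of radius $\ell\in[1,L/10]$, with $|D^mX|\le\ell^{-m}$ for $m\le2$. Then
\begin{equation}
\|W(X)\|_{L^p(\P)}\le C\ell^{3d/4-1}.
\end{equation}
In addition, $\|\bar\varphi\|_{L^p(\P)}\le CL^{1-d/4}$.
\end{lemma}

\begin{proof}
Let $\Phi_\theta$ be the flow of $X$, with $|\theta|\le c\ell$. Proposition~\ref{prop:main} applies to $\Phi_\theta$ and $\theta X$ with $\delta=|\theta|/\ell$. Since $\Phi_\theta$ preserves volume, the spring term changes by
\[
L^{-2}\int_E(t\circ\Phi_\theta-t)\,dx=\theta L^{-2}\int_EX\cdot e\,dx+O(\theta^2\ell^{d-2}).
\]
The flux of $X$ through each horizontal plane is zero, so $\int_EX\cdot e=\int u\,X\cdot e$. Using $\Phi_\theta E$ as a competitor and Proposition~\ref{prop:basic}(2), we obtain
\begin{equation}\label{eq:GEineq}
\GE^{\Phi_\theta\Pi}-\GE^\Pi\le\theta W(X)+C\theta^2\ell^{d-2}.
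\end{equation}

Conditionally on the points outside the ball, $\Phi_\theta\Pi$ and $\Pi$ have the same law. By Proposition~\ref{prop:conc}, the left side of~\eqref{eq:GEineq} has $L^p(\P)$ norm at most $C\ell^{d/2}$. Applying~\eqref{eq:GEineq} with both signs of $\theta$ gives, for $\theta>0$,
\[
\|W(X)\|_{L^p(\P)}\le C(\ell^{d/2}/\theta+\theta\ell^{d-2}).
\]
Take $\theta=c\ell^{1-d/4}$.

For the last claim, argue in the same way with $\theta=L^{1-d/4}$ and the identity
\[
H^{\Pi+\theta e}(E+\theta e)=H^\Pi(E)+L^{d-2}(\theta\bar\varphi+\theta^2/2).\qedhere
\]
\end{proof}

\section{Localization}\label{sec:loc}

In this section, we prove Theorems~\ref{thm:torus} and~\ref{thm:high} and Corollary~\ref{cor:plateau}.

\subsection{Bending fields}
Let $\rho=\rho(t):=\sqrt{1+t^2}$. For a function $s$ on $\T_L$, write $s_t:=\exp(\rho^2\Delta/2)s$ and define
\begin{equation}\label{eq:bend}
X[s](y,t):=\big(-t\nabla s_t(y),\ s_t(y)\big).
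\end{equation}
Since $\partial_ts_t=t\Delta s_t$, this field is divergence free. With $i,j\le d$ and $*$ denoting the vertical index, its strain is
\begin{equation}\label{eq:strain}
\Sigma_{ij}=-t\,\partial_i\partial_js_t,\qquad \Sigma_{**}=t\,\Delta s_t,\qquad \Sigma_{i*}=-\tfrac12t^2\,\partial_i\Delta s_t .
\end{equation}
The first derivatives of $s$ have cancelled, which is the purpose of~\eqref{eq:bend}.

Set $G:=M(|\nabla^2s|+L^{-2}|s|)$. The standard bounds on the heat kernel give $|s_t(y)|\le CL^2G(y)$ and
\[
|\nabla^{2+m}s_t(y)|\le C_m\rho^{-m}(1+|y-y'|/\rho)^d\,G(y')\qquad\text{for all }y'.
\]
Each entry of $D^2X[s]$ is a linear combination of terms $t^m\nabla^{2+m}s_t$ with $m\le3$. Hence
\begin{equation}\label{eq:pointwise}
\frac{|\Sigma(y,t)|}{|t|}+\sup_{B_1(y,t)}|D^2X[s]|\le C\Big(1+\frac{|y-y'|}\rho\Big)^dG(y')\qquad\text{for all }y'.
\end{equation}

\begin{lemma}\label{lem:noise}
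There is a random function $w$ on $\T_L$ with $\sup_y\|w(y)\|_{L^p(\P)}\le C\mathfrak h_L$ such that, simultaneously for all $s$ with $\Delta s\in L^1$,
\begin{equation}
W(X[s])=\int w\,\Delta s+\bar\varphi\,L^{-2}\int s .
\end{equation}
\end{lemma}

\begin{proof}
For constant $s$ we have $X[s]=se$, which accounts for the last term. Assume now that $s$ has mean zero. For any function $U(y,t)$, the field $X_U:=(-\nabla\partial_tU,\Delta U)$ is divergence free, and $X[s]=X_U$ for $U=\Delta^{-1}s_t$.

Take a Littlewood--Paley partition $\sum_\ell\zeta_\ell(k)=1$ on $\{k\ne0\}$, indexed by $\ell=1,2,4,\dots$. Here $\zeta_1$ is supported in $\{|k|\ge1/2\}$, and for $\ell\ge2$ the function $\zeta_\ell=\zeta(\ell\,\cdot)$ is supported in $\{1/2\le\ell|k|\le2\}$. Then $U=\sum_{\ell\le L}U_\ell*\Delta s$, where $U_\ell(\cdot,t)$ has symbol
\[
\zeta_\ell(k)\,|k|^{-4}\exp(-\rho^2|k|^2/2).
\]
This kernel is the periodization of a function on $\R^{d+1}$ whose derivatives of order $m\le4$ are bounded by $C\ell^{4-d-m}(1+|x|/\ell)^{-d-2}$.

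Split that function with a partition of unity into pieces supported in balls of radius $\max(1,\ell/10)$. Lemma~\ref{lem:small} applies to a multiple of the field of each piece, and these multiples are summable. Consequently, for every $y$,
\[
\big\|W\big(X_{U_\ell(\cdot-y,\cdot)}\big)\big\|_{L^p(\P)}\le C\ell^{2-d}\,\ell^{3d/4-1}=C\ell^{1-d/4}.
\]
Define $w(y):=\sum_{\ell\le L}W(X_{U_\ell(\cdot-y,\cdot)})$, and note that $\sum_{\ell\le L}\ell^{1-d/4}\le C\mathfrak h_L$.
\end{proof}

\subsection{Flat cubes}
A \emph{dyadic cube} is $\T_L$ or one of the half-open cubes obtained from it by repeated bisection. We write $kQ$ for the open concentric cube with $k$ times the side of $Q$, and set
\[
\hgt(Q):=\esssup\{|t|:(y,t)\in E\triangle\Hh,\ y\in3Q\}.
\]
The next proposition is proved in Section~\ref{sec:apriori}. The constant $\tau>0$ in it is the homogenized surface tension.

\begin{prop}\label{prop:flat}
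Let $d\ge2$. There are $\gamma_0,C>0$ such that the following holds for all $\gamma\le\gamma_0$ and $\eps>0$. Each dyadic cube $Q$, of side $R$, can be declared good or bad, depending on $\Pi$, so that cubes with $R<1/\eps$ are bad and
\begin{equation}\label{eq:bad}
\P(Q\text{ is bad})\le C_{\gamma,\eps}\exp(-c_{\gamma,\eps}R^{d-1}).
\end{equation}
If $\T_L$ is good, then $\hgt(\T_L)\le\gamma L$. If $Q$ is good and $\hgt(Q)\le\gamma R$, then there is a $C^1$ function $\phi:2Q\to[-\gamma R,\gamma R]$ with $|\nabla\phi|\le C\gamma$ such that:
\begin{enumerate}
\item Above $2Q$, we have $\{t<\phi-\eps R\}\subset E\subset\{t<\phi+\eps R\}$.
\item $\sup_{2Q}|\phi|\le C\avg_{3Q}|\varphi|+\eps R$.
\item Let $Q'$ be a child of $Q$, and let $\Gamma$ be the graph of $\phi$ above $Q'$. For every field $B$ of symmetric trace-free matrices on $Q\times[-\gamma R,\gamma R]$ with $|B|+R|DB|\le1$,
\[
\Big|\int_{S\cap(Q'\times\R)}T:B\,d\cH^d-\tau\int_\Gamma(I-\nu\otimes\nu):B\,d\cH^d\Big|\le\eps R^d .
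\]
\end{enumerate}
\end{prop}

\subsection{Upper bound on height fluctuations}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Let $q:=p/(p-1)$. We take $\gamma$ small depending on $p$, and then $\eps\le\gamma^2$ small depending on $\gamma$. Until the last step, constants denoted by $C$ do not depend on these two parameters.

Let $\cR(y)$ be the largest side of a bad cube containing $y$. If $\T_L$ is bad, then $h_E\le CL=C\cR$. Assume in Steps 1--3 that $\T_L$ is good.

\smallskip
\emph{Step 1: a stopping partition.} Call a cube of side $R$ \emph{flat} if it is good and its height $\hgt$ is at most $\gamma R$. The cube $\T_L$ is flat. Bisect flat cubes repeatedly, stopping at cubes that are not flat. This gives a finite partition of $\T_L$ in which every cube $Q'$ has a flat parent $Q$. If $Q$ has side $R$, define $\hat h:=\gamma R$ on $Q'$. Then
\[
|\varphi|\le\hat h,\qquad h_E\le\hat h,\qquad 1\le\hat h\le\gamma L .
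\]

If $Q'$ is bad, then $\hat h\le\cR$ on $Q'$. Otherwise $\hgt(Q')>\gamma R/2$. Since $3Q'\subset2Q$, parts (1) and (2) of Proposition~\ref{prop:flat} then give $\gamma R\le C\avg_{3Q}|\varphi|$. In both cases $\hat h\le CM\varphi+\cR$, and so
\begin{equation}\label{eq:envelope}
\|\hat h\|_p\le C\|\varphi\|_p+\|\cR\|_p .
\end{equation}

\smallskip
\emph{Step 2: the test field.} Let $\psi:=|\varphi|^{p-2}\varphi$, and let $s$ solve
\[
-\tau\Delta s+L^{-2}s=\psi\quad\text{on }\T_L .
\]
The Calder\'on--Zygmund estimate on the unit torus, rescaled, and the maximal inequality give
\begin{equation}\label{eq:CZ}
\|\Delta s\|_q+L^{-2}\|s\|_q+\|MG\|_q+\|M\psi\|_q\le C\|\varphi\|_p^{p-1}.
\end{equation}
Put $X:=X[s]$. For a cube $Q'$ of the partition, let $W_{Q'}$ be the expression~\eqref{eq:W} with both integrals restricted to $Q'\times\R$. We claim that
\begin{equation}\label{eq:local}
\Big|W_{Q'}-\int_{Q'}|\varphi|^p\Big|\le C\gamma\int_{Q'}\hat h\,\big(MG+M\psi+\hat h^{p-1}\big).
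\end{equation}

\smallskip
\emph{Step 3: proof of~\eqref{eq:local}.} Let $Q$, $R$ and $\phi$ belong to the parent of $Q'$, and set
\[
r:=\gamma^2R=\gamma\hat h\ge1,\qquad \mathcal G:=\int_{3Q}G\le C\int_{Q'}MG .
\]
We call an error \emph{admissible} if it is at most $Cr\mathcal G$.

Let $\tilde G(y,t)$ be the average of $G$ over the ball of radius $\rho(t)$ around $y$. For fixed $y'$, the points of $S$ with $|y-y'|\le\rho\in[2^j,2^{j+1})$ have area at most $C2^{jd}$, by Proposition~\ref{prop:basic}(2). Fubini's theorem gives
\begin{equation}\label{eq:shell}
\int_{S\cap(Q'\times\R)\cap\{2^j\le\rho<2^{j+1}\}}\tilde G\,d\cH^d\le C\mathcal G\qquad\text{for every }j\ge0 .
\end{equation}
By~\eqref{eq:stress}, \eqref{eq:pointwise} and~\eqref{eq:shell}, replacing $V_X$ by $T:\Sigma$ costs at most $C\mathcal G\log R$. This is admissible, because $R\ge1/\eps$ and $\eps$ is small.

Let $\chi:\R\to[0,1]$ be smooth, vanish on $[-1,1]$ and equal $1$ outside $[-2,2]$. Write $\Sigma=B+B'$ with $B:=\chi(t/r)\Sigma$. By~\eqref{eq:pointwise} and~\eqref{eq:shell}, the integral of $|B'|$ over $S\cap(Q'\times\R)$ is at most $C\sum_{2^j\le4r}2^j\mathcal G$, which is admissible. Its integral over $\Gamma$ is at most $Cr\int_{Q'}G$, which is admissible too.

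The field $B$ is symmetric and trace free. On its support $\rho\ge r$, so~\eqref{eq:pointwise} gives
\[
|B|+R|DB|\le C_\gamma R\inf_QG\le C_\gamma R^{1-d}\mathcal G\quad\text{on }Q\times[-\gamma R,\gamma R].
\]
Proposition~\ref{prop:flat}(3) therefore applies with error $\eps C_\gamma R\,\mathcal G$, which is admissible for small $\eps$. So far we have shown that
\[
\int_{S\cap(Q'\times\R)}V_X\,d\cH^d=\tau\int_\Gamma(I-\nu\otimes\nu):\Sigma\,d\cH^d+O(r\mathcal G).
\]
On $\Gamma$ we have $\nu=e+O(\gamma)$ and $|\Sigma|\le C\hat hG$. Since $\Sigma$ is trace free, the integrand on the right is $-\Sigma_{**}+O(rG)$. By~\eqref{eq:strain},
\begin{equation}\label{eq:areapart}
\int_{S\cap(Q'\times\R)}V_X\,d\cH^d=-\tau\int_{Q'}\phi(y)\,(\Delta s)_{\phi(y)}(y)\,dy+O(r\mathcal G).
\end{equation}

Next we treat the spring. For $|t|\le\hat h$, the equation $\partial_ts_t=t\Delta s_t$ gives $|s_t(y)-s_{\phi(y)}(y)|\le C\hat h^2G(y)$. Also $|\varphi-\phi|\le\eps R\le r$ and $\hat h^2\le\gamma^2L^2$. Therefore
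\begin{equation}\label{eq:springpart}
L^{-2}\int_{Q'\times\R}u\,s_t\,dx=L^{-2}\int_{Q'}\phi(y)\,s_{\phi(y)}(y)\,dy+O(r\mathcal G).
\end{equation}
Adding~\eqref{eq:areapart} and~\eqref{eq:springpart} and using the equation for $s$, we find
\[
W_{Q'}=\int_{Q'}\phi(y)\,\psi_{\phi(y)}(y)\,dy+O(r\mathcal G).
\]

Finally, for almost all $y,y'\in2Q$,
\[
|\psi(y')-\psi(y)|\le C\hat h^{p-2}(\gamma|y-y'|+r),
\]
where $\hat h$ still denotes $\gamma R$. The heat kernel in $\psi_{\phi(y)}$ has width at most $2\hat h$, while $Q'$ is at distance at least $\hat h/(2\gamma)$ from the complement of $2Q$. Splitting the convolution accordingly gives
\[
|\psi_{\phi(y)}(y)-\psi(y)|\le C\gamma\big(\hat h^{p-1}+M\psi(y)\big)\qquad\text{for almost every }y\in Q'.
\]
Together with $|\phi-\varphi|\le\gamma\hat h$, this proves~\eqref{eq:local}.

\smallskip
\emph{Step 4: absorbing the error.} Sum~\eqref{eq:local} over the partition. H\"older's inequality, \eqref{eq:CZ} and~\eqref{eq:envelope} yield
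\[
\|\varphi\|_p^p\le W(X)+C\gamma\|\hat h\|_p^p\le W(X)+C\gamma\big(\|\varphi\|_p^p+\|\cR\|_p^p\big).
\]
Choose $\gamma$ so that $C\gamma\le1/2$. By Lemma~\ref{lem:noise} and~\eqref{eq:CZ},
\[
W(X)\le C\big(\|w\|_p+L^{d/p}|\bar\varphi|\big)\|\varphi\|_p^{p-1}.
\]
Combining these bounds with~\eqref{eq:envelope} gives
\[
\|h_E\|_p\le C\big(\|w\|_p+L^{d/p}|\bar\varphi|+\|\cR\|_p\big).
\]
This also holds when $\T_L$ is bad.

Raise it to the power $p$ and take expectations. Lemmas~\ref{lem:small} and~\ref{lem:noise} control the first two terms, and~\eqref{eq:bad} gives $\E\,\cR(y)^p\le C$. The theorem follows, since the law of $E_L$ is invariant under horizontal translations.
\end{proof}

\subsection{Entire minimizers}\label{sec:entire}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
Lift $(\Pi,E_L)$ to $\R^{d+1}$. By Proposition~\ref{prop:basic}(2), the laws of these pairs are tight for vague convergence of $\Pi$ and $L^1_{\rm loc}$ convergence of $E$. Take a subsequential limit as $L\to\infty$, realized as an almost sure limit. The limiting point process is Poisson, and the limiting pair is horizontally stationary.

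The weights converge locally uniformly and the spring force tends to zero locally uniformly. The usual gluing argument~\cite[Theorem 21.14]{Mag}, recalled in Section~\ref{sec:hom}, shows that the limit is an entire minimizer. The height $h_E(0)$ is lower semicontinuous in $L^1_{\rm loc}$. Fatou's lemma and Theorem~\ref{thm:torus} thus bound all of its moments.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:plateau}]
Let $\lambda:=L^\eps/2$. Couple, with the same disorder, two minimizers $E^\pm$ given by Theorem~\ref{thm:high} for the hyperplanes $\{t=\pm\lambda\}$. Outside an event of probability $C_pL^{d-p\eps}$, we have
\[
\{t<-2\lambda\}\subset E^-\subset\Hh\subset E^+\subset\{t<2\lambda\}\quad\text{above }B_{L+1}.
\]
Let $F$ be a competitor. Then $F\cup E^+$ is a bounded modification of $E^+$. Minimality of $E^+$ and the inequality
\[
A^\Pi(F\cap E^+)+A^\Pi(F\cup E^+)\le A^\Pi(F)+A^\Pi(E^+)
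\]
show that replacing $F$ by $F\cap E^+$ does not increase the area. The same holds for then taking the union with $E^-$. Hence the minimum is attained between $E^-$ and $E^+$.
\end{proof}

\section{Delocalization}\label{sec:deloc}

We prove Theorem~\ref{thm:low} by modifying a plane-like minimizer together with its disorder. In randomly chosen blocks we lift the surface and add points near it. In the other blocks we delete points far above the surface, so that the disorder stays Poisson. For $d\le4$ this lowers the energy density.

\begin{proof}[Proof of Theorem~\ref{thm:low}]
If $\E\,h_{E_L}(0)$ were bounded along a subsequence, the argument of Section~\ref{sec:entire} would produce a stationary plane-like minimizer. It therefore suffices to exclude these. Suppose that $(\Pi,E)$ is one, and write $S:=\partial^*E$. The Poisson process is ergodic under horizontal translations, so after passing to an ergodic component we may assume that the pair is ergodic.

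\smallskip
\emph{Step 1: the energy density is optimal.} Let $\mathfrak e:=\E\,A^\Pi(E;[0,1)^d\times\R)$. Comparison with $\Hh$ shows that $\mathfrak e<\infty$. Let $(\Pi',E')$ be any pair that is invariant in law under $\ell\Z^d$, with $\Pi'$ Poisson of intensity $\kappa$ and $\sup_y\E\,h_{E'}(y)<\infty$. Then
\begin{equation}\label{eq:optimal}
\E\,A^{\Pi'}(E';[0,\ell)^d\times\R)\ge\mathfrak e\,\ell^d .
\end{equation}
To see this, couple the two pairs so that $\Pi'=\Pi$, and replace $E$ by $E'$ above a cube of side $N$. The side walls have expected area $O(N^{d-1})$. Minimality of $E$ gives~\eqref{eq:optimal} as $N\to\infty$.

\smallskip
\emph{Step 2: the modification.} Since $a^\Pi>g(0)$ almost everywhere on $S$, we can fix $r\in(0,1)$ and $b>1$ with
\[
\alpha:=\E\int_{S\cap([0,1)^d\times[1-b,b-1])}(a^\Pi-g(r))_+\,d\cH^d>0 .
\]
From now on constants may depend on $r$, $b$, $\alpha$ and $\mathfrak e$. Since $\mathfrak e<\infty$,
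\[
\beta_\lambda:=\E\,\cH^d\big(S\cap([0,1)^d\times[\lambda-b-1,\lambda+b+1])\big)\to0\quad\text{as }\lambda\to\infty .
\]

Fix a large $\lambda$, and then let $\ell\to\infty$. Put $Q:=[0,\ell)^d$, $Q_0:=[\ell/3,2\ell/3)^d$ and $K:=Q_0\times[\lambda-b,\lambda+b]$. Choose $s$ that equals $\lambda$ within distance $2$ of $Q_0$, vanishes within distance $2$ of $Q^c$, and satisfies $|\nabla^js|\le C\lambda\ell^{-j}$ for $j=1,2$. The map $\Phi(y,t):=(y,t+s(y))$ preserves volume. Set
\[
m:=\kappa|K|,\qquad n:=\lceil\lambda^3\ell^{d-2}\rceil,\qquad \sigma:=\tfrac12\exp(-n^2/m),\qquad \mathcal I:=\Z\cap[m/2,m].
\]
Because $d\le4$, the number $\sigma$ stays bounded away from zero as $\ell\to\infty$. This is the only use of the dimension.

Let $(\pi_k)$ be the Poisson distribution of mean $m$. Perform the following operation above $Q$, and independently above each of its translates by $\ell\Z^d$.
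\begin{itemize}
\item With probability $\sigma$, apply $\Phi$ to both $\Pi$ and $E$. If the number of points in $K$ then belongs to $\mathcal I$, add $n$ independent uniform points of $K$.
\item Otherwise keep $E$. If $K$ contains $k+n$ points with $k\in\mathcal I$, then with probability $\frac\sigma{1-\sigma}\frac{\pi_k}{\pi_{k+n}}$ delete $n$ of them, chosen uniformly.
\end{itemize}
The last probability is at most one, since $\pi_k/\pi_{k+n}\le(1+n/m)^n\le\exp(n^2/m)$.

Before points are added or deleted, the configuration is Poisson and independent of which option was chosen. For $k\in\mathcal I$, the transitions $k\to k+n$ and $k+n\to k$ both have probability $\sigma\pi_k$. Given their number, the points in $K$ remain uniform and independent of the others. Thus the resulting process $\Pi'$ is Poisson, and the resulting pair satisfies~\eqref{eq:optimal}.

\smallskip
\emph{Step 3: the change in energy.} The energy above $Q$ is affected only by the operation above $Q$. There are three contributions to its expected change.

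For the lift, apply Proposition~\ref{prop:main} and~\eqref{eq:stress} with $X=se$. Stationarity and $\int\nabla s=0$ give $\E\int_ST:DX=0$. The lift therefore contributes at most $C\sigma\lambda^2\ell^{d-2}\le C\sigma n/\lambda$.

Adding points never raises the weight. Suppose that $x\in S$ and $B_r(\Phi x)\subset K$. With probability at least $cn/|K|$, an added point falls in this ball and lowers the weight at $\Phi x$ by at least $(a^\Pi(x)-g(r))_+$. Points are added after the lift with probability tending to $1/2$. By the $L^1$ ergodic theorem, the additions contribute at most $-(c-o(1))\sigma n$.

A deletion occurs with probability at most $\sigma$, and it removes each point of $K$ with conditional probability at most $2n/m$. The weight at $x$ changes only if its nearest point is removed. Given $(\Pi,E)$ and that a deletion occurs, the expected cost is thus at most $Cn/m$ times the area of $S$ within distance $1$ of $K$. By the $L^1$ ergodic theorem, the deletions contribute at most $Cn(\sigma\beta_\lambda+o(1))$.

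Since $\sigma$ is bounded below, the total expected change is at most
\[
\sigma n\big(C/\lambda+C\beta_\lambda-c+o(1)\big).
\]
This is negative when first $\lambda$ and then $\ell$ are large, contradicting~\eqref{eq:optimal}.
\end{proof}

\section{Existence, a priori estimates and homogenization}\label{sec:apriori}

\subsection{Existence and preliminary bounds}

\begin{proof}[Proof of Proposition~\ref{prop:basic}]
The weight is continuous and bounded between positive constants, so the direct method gives a minimizer. By submodularity, the union of two minimizers is a minimizer, and lower semicontinuity then gives a largest one. Comparison with $\Hh$ bounds its perimeter by $CL^d$.

Let $v(t)$ be the volume of $E$ above height $t>0$. Removing this part of $E$ shows that, for almost every $t$,
\[
g(0)\Per(E;\T_L\times(t,\infty))+L^{-2}t\,v(t)\le g(1)\,|v'(t)|\le g(1)L^d .
\]
In particular $v(L)\le CL^{d+1}$. For $t\ge L$, the isoperimetric inequality in $\T_L\times\R$ then gives $v^{d/(d+1)}\le C|v'|$, so $v(CL)=0$. The lower side is symmetric. This proves (1), and shows that the spring force near $S$ is at most $C/L$.

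Comparison with $E\setminus B_r(x)$ gives (2) for $r\le L/3$, and larger radii follow by covering. For $v(r):=|E\cap B_r(x)|$, the same comparison and the isoperimetric inequality give $v^{d/(d+1)}\le Cv'+Cv/L$. The last term can be absorbed when $r\le cL$, and integration gives the first bound in (3). The second follows by comparison with $E\cup B_r(x)$. In particular, $S$ and $\partial^*E$ agree up to an $\cH^d$-null set.
\end{proof}

\subsection{Homogenization}\label{sec:hom}
We use the following qualitative theorem~\cite{CDSZ}; see~\cite{BR} for its formulation for partitions. Let $a$ be a stationary ergodic weight bounded between positive constants. Almost surely, for every ball $B$, the functionals
\[
F\mapsto\int_{\partial^*F\cap B}a(Rx)\,d\cH^d
\]
$\Gamma$-converge in $L^1(B)$, as $R\to\infty$, to $\int_{\partial^*F\cap B}\tau(\nu)\,d\cH^d$ for a deterministic positive function $\tau$. For $a=a^\Pi$, rotation invariance makes $\tau$ a constant.

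\begin{proof}[Proof of Proposition~\ref{prop:flat}]
\emph{Step 1: good cubes.} Enumerate all quadruples $(\Theta,B,F,k)$ of the following kind.
\begin{itemize}
\item $\Theta=\exp(Z)$, where $Z$ is a rational symmetric trace-free matrix of operator norm at most $1/2$.
\item $B$ is a rational ball of radius less than $1/10$.
\item $F$ belongs to a fixed countable $L^1$-dense family of subsets of $B$.
\item $k$ is a positive integer.
\end{itemize}
For a dyadic cube $Q$ with center $y_Q$ and side $R$, let
\[
a_Q^\Theta(x):=g\big(\dist(Rx,\Theta(\Pi-(y_Q,0)))\big).
\]
To the $j$th quadruple associate
\[
m_j(Q):=\min_{F'\subset B}\Big\{\int_{\partial^*F'\cap B}a^\Theta_Q\,d\cH^d+k|F'\triangle F|\Big\}.
\]
Let $m_j^*$ be the same minimum with the constant weight $\tau$. For an integer $N\ge\max(10,1/\eps)$, call $Q$ \emph{$N$-good} if $R\ge N$ and $|m_j(Q)-m_j^*|\le1/N$ for all $j\le N$.

The variable $m_j(Q)$ depends on $\Pi$ only in a region of diameter less than $L$, and $\det\Theta=1$. It therefore has the same law as for a Poisson process in $\R^{d+1}$ with $\Theta=I$. The homogenization theorem and compactness in $BV$ give $\E\,m_j(Q)\to m_j^*$ as $R\to\infty$.

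Changing $\Pi$ in a unit cube changes the weight only in a ball of radius $C/R$. Removing that ball from a minimizer shows that $m_j(Q)$ changes by at most $C_jR^{-d}$. At most $CR^{d+1}$ unit cubes matter. The bounded differences inequality~\cite{McD} thus gives~\eqref{eq:bad} for every fixed $N$.

It remains to show that the other assertions hold when $N$ is large, depending on $\gamma$ and $\eps$. If not, there are counterexamples with $N\to\infty$. Translate and rescale them so that the cube becomes the unit cube $Q$ centered at $0$, and denote the resulting sets, surfaces, stresses and weights by $E_N$, $S_N$, $T_N$ and $a_N^\Theta$. Pass to a subsequence along which $E_N\to E_*$ in $L^1_{\rm loc}$ and $(R/L)^2\to\mu\in[0,1]$.

\smallskip
\emph{Step 2: the limit is a minimizer.} The numbers $m_j$ are values of Moreau--Yosida regularizations. Their convergence implies that, on each ball $B$ of our family and for each $\Theta$, the area with weight $a_N^\Theta$ $\Gamma$-converges to $\tau\Per$ \cite[Chapter 9]{DM}. Covering by disjoint balls extends the lower bound to all open sets. Integrating over level sets, we obtain
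\begin{equation}\label{eq:liminf}
\liminf_N\int_{\partial^*F_N}\chi\,a_N^\Theta\,d\cH^d\ge\tau\int_{\partial^*F}\chi\,d\cH^d
\end{equation}
whenever $F_N\to F$ in $L^1_{\rm loc}$ and $\chi\ge0$ is continuous with compact support.

Let $F$ be a compact modification of $E_*$ inside a ball $B$ of the family, and let $F_N$ be a recovery sequence for $F$ in $B$. Along a subsequence, we can choose a sphere inside $B$ that surrounds $F\triangle E_*$, carries no limiting area, and meets $F_N\triangle E_N$ in a set of area tending to zero. Glue $F_N$ inside this sphere to $E_N$ outside it. Minimality of $E_N$ and~\eqref{eq:liminf} show that $E_*$ minimizes $\tau\Per(F)+\mu\int_Ft\,dx$ in $B$. The choice $F=E_*$ gives
\begin{equation}\label{eq:energyconv}
a_N^I\,\cH^d|_{S_N}\rightharpoonup\tau\,\cH^d|_{S_*},\qquad S_*:=\partial^*E_* .
\end{equation}
By Proposition~\ref{prop:basic}(3), every limit point of the surfaces $S_N$ lies in $\overline{S_*}$.

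If the original cubes are the whole torus, then $\mu=1$, the set $E_*$ is periodic, and $E_*\triangle\Hh$ is bounded vertically. Its first variation along the field $te$, computed over one period, gives
\[
0=\tau\int_{S_*}\big(1-(\nu\cdot e)^2\big)\,d\cH^d+2\int_{E_*\triangle\Hh}|t|\,dx .
\]
Hence $E_*=\Hh$, and $\hgt(\T_L)\le\gamma L$ for large $N$. This proves the assertion about $\T_L$.

\smallskip
\emph{Step 3: the limit is a graph.} Suppose now that $\hgt(Q)\le\gamma$ in the rescaled variables. Above $3Q$, the set $E_*$ is a $\Lambda$-minimizer of perimeter, for a fixed $\Lambda$ and in balls of fixed radius. It agrees with $\Hh$ there outside $\{|t|\le\gamma\}$.

For $\gamma\le\gamma_0$, De Giorgi's $\eps$-regularity theorem~\cite[Chapters 22 and 26]{Mag} shows that $E_*$ is, above $\frac52Q$, the subgraph of a function $\phi$ with $\|\phi\|_{C^{1,1/4}}\le C$. This function solves
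\[
\tau\dv\Big(\frac{\nabla\phi}{\sqrt{1+|\nabla\phi|^2}}\Big)=\mu\phi .
\]
Regard this as a linear, uniformly elliptic equation with H\"older coefficients. Interior estimates~\cite[Chapter 8]{GT} give
\[
\|\phi\|_{C^1(2Q)}\le C\avg_{\frac52Q}|\phi|\le C\gamma,
\]
with $C$ independent of $\gamma$. Assertions (1) and (2) follow for large $N$, from the convergence of $E_N$ and the location of the limit points of $S_N$.

\smallskip
\emph{Step 4: the stress converges.} Let $Z$ be a rational symmetric trace-free matrix, let $\theta>0$ be small and rational, and put $\Theta:=\exp(\theta Z)$. Apply Proposition~\ref{prop:main} to $\Phi(x)=\Theta x$ and $X(x)=\theta Zx$. For this field $V_X=\theta\,T:Z$. Thus, for continuous compactly supported $\chi\ge0$,
\[
\int_{\Theta S_N}(\chi\circ\Theta^{-1})\,a_N^\Theta\,d\cH^d\le\int_{S_N}\chi\,a_N^I\,d\cH^d+\theta\int_{S_N}\chi\,T_N:Z\,d\cH^d+C_{\chi,Z}\theta^2 .
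\]
By~\eqref{eq:liminf}, the lower limit of the left side is at least
\[
\tau\int_{\Theta S_*}\chi\circ\Theta^{-1}\,d\cH^d=\tau\int_{S_*}\chi\,\big(1+\theta\,(I-\nu\otimes\nu):Z\big)\,d\cH^d+O(\theta^2).
\]
Subtract~\eqref{eq:energyconv}, divide by $\theta$ and let $\theta\to0$. Doing the same for $-Z$, we conclude that
\[
\int_{S_N}\chi\,T_N:Z\,d\cH^d\longrightarrow\tau\int_{S_*}\chi\,(I-\nu\otimes\nu):Z\,d\cH^d .
\]
By linearity, this extends to all continuous, compactly supported, symmetric trace-free fields.

The stresses are uniformly bounded, and the graph $S_*$ gives no area to $\partial Q'\times\R$. By~\eqref{eq:energyconv}, the convergence therefore persists when the integrals are restricted to $Q'\times\R$. By the Arzel\`a--Ascoli theorem, it is uniform over fields with $|B|+|DB|\le1$. Hence (3) also holds for large $N$, contradicting the choice of the counterexamples.
\end{proof}

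\begin{thebibliography}{99}
\bibitem{AW} M. Aizenman and J. Wehr. Rounding effects of quenched randomness on first-order phase transitions. \emph{Comm. Math. Phys.} 130, 1990.
\bibitem{All} W. K. Allard. On the first variation of a varifold. \emph{Ann. of Math.} 95, 1972.
\bibitem{AL} M. Avellaneda and F.-H. Lin. Compactness methods in the theory of homogenization. \emph{Comm. Pure Appl. Math.} 40, 1987.
\bibitem{BR} A. Bach and M. Ruf. Fluctuation estimates for the multi-cell formula in stochastic homogenization of partitions. \emph{Calc. Var. Partial Differential Equations} 61, 2022.
\bibitem{BD} Y. Bakhtin and D. Dow. Differentiability of limit shapes in continuous first passage percolation models. Preprint, 2024.
\bibitem{BGP} M. Bassan, S. Gilboa and R. Peled. Non-constant ground configurations in the disordered ferromagnet. arXiv:2309.06437, 2023.
\bibitem{BAK} G. Ben Arous and P. Kivimae. Wandering exponents and the free energy of the high-dimensional elastic polymer. arXiv:2605.05631, 2026.
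\bibitem{BK} A. Bovier and C. K\"ulske. A rigorous renormalization group method for interfaces in random media. \emph{Rev. Math. Phys.} 6, 1994.
\bibitem{CL} L. A. Caffarelli and R. de la Llave. Planelike minimizers in periodic media. \emph{Comm. Pure Appl. Math.} 54, 2001.
\bibitem{CP} L. A. Caffarelli and I. Peral. On $W^{1,p}$ estimates for elliptic equations in divergence form. \emph{Comm. Pure Appl. Math.} 51, 1998.
\bibitem{CDSZ} F. Cagnetti, G. Dal Maso, L. Scardia and C. I. Zeppieri. Stochastic homogenisation of free-discontinuity problems. \emph{Arch. Ration. Mech. Anal.} 233, 2019.
\bibitem{DM} G. Dal Maso. \emph{An Introduction to $\Gamma$-Convergence}. Birkh\"auser, 1993.
\bibitem{DMM} G. Dal Maso and L. Modica. Nonlinear stochastic homogenization. \emph{Ann. Mat. Pura Appl.} 144, 1986.
\bibitem{DEHP} B. Dembin, D. Elboim, D. Hadas and R. Peled. Minimal surfaces in random environment. arXiv:2401.06768, 2024.
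\bibitem{DEP} B. Dembin, D. Elboim and R. Peled. Minimal surfaces in strongly correlated random environments. arXiv:2504.10379, 2025.
\bibitem{DG} B. Dembin and C. Garban. Superconcentration for minimal surfaces in first passage percolation and disordered Ising ferromagnets. \emph{Probab. Theory Related Fields} 190, 2024.
\bibitem{DZ} J. Ding and Z. Zhuang. Long range order for random field Ising and Potts models. \emph{Comm. Pure Appl. Math.} 77, 2024.
\bibitem{Fis} D. S. Fisher. Interface fluctuations in disordered systems: $5-\epsilon$ expansion and failure of dimensional reduction. \emph{Phys. Rev. Lett.} 56, 1986.
\bibitem{GT} D. Gilbarg and N. S. Trudinger. \emph{Elliptic Partial Differential Equations of Second Order}. Springer, 2001.
\bibitem{HN} C. D. Howard and C. M. Newman. Geodesics and spanning trees for Euclidean first-passage percolation. \emph{Ann. Probab.} 29, 2001.
\bibitem{HH} D. A. Huse and C. L. Henley. Pinning and roughening of domain walls in Ising systems due to random impurities. \emph{Phys. Rev. Lett.} 54, 1985.
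\bibitem{IM} Y. Imry and S.-K. Ma. Random-field instability of the ordered state of continuous symmetry. \emph{Phys. Rev. Lett.} 35, 1975.
\bibitem{Lar} A. I. Larkin. Effect of inhomogeneities on the structure of the mixed state of superconductors. \emph{Sov. Phys. JETP} 31, 1970.
\bibitem{Mag} F. Maggi. \emph{Sets of Finite Perimeter and Geometric Variational Problems}. Cambridge University Press, 2012.
\bibitem{McD} C. McDiarmid. Concentration. In \emph{Probabilistic Methods for Algorithmic Discrete Mathematics}. Springer, 1998.
\bibitem{OPW} F. Otto, M. Palmieri and C. Wagner. On minimizing curves in a Brownian potential. arXiv:2503.12471, 2025.
\bibitem{Tal} M. Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 81, 1995.
\end{thebibliography}

\end{document}
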